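# The heat kernel and the diffusion bridge along an abnormal geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the correction to Varadhan's formula along a regular abnormal minimizer of corank one, in any rank and dimension. It is a stretched exponential:
$$p_t(a,b)=\exp\big(-d(a,b)^2/2t-(c+o(1))/\sqrt t\,\big),$$
and we identify $c>0$. The bridge has transversal Ornstein–Uhlenbeck fluctuations of size $t^{3/4}$. In rank two it also makes exactly one loop of size $t^{1/2}$, whose shape is Euler's soliton elastica. For arbitrary minimizers we prove a power-saving lower bound in Léandre's theorem, which is optimal in step three, and a logarithmic one in step two.

## 1. Introduction

Let $M$ be a complete connected sub-Riemannian manifold of dimension $n$, with bracket-generating distribution $D$ of rank $k+1\ge2$, distance $d$, and a smooth volume. Let
$$\mathcal L=\tfrac12\operatorname{div}\nabla+V,$$
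where $\nabla$ is the horizontal gradient and $V$ is a smooth horizontal field. Let $p_t$ be the minimal heat kernel of $\mathcal L$. We study $p_t(a,b)$ and the bridge from $a$ to $b$ as $t\to0$.

### Previous results

Léandre [Le] proved $\log p_t=-d^2/2t+o(1/t)$. Finer results are known in the following cases.

* On the diagonal, Ben Arous [BA2] expanded the kernel, and Habermann [H] found the scaling limit of the diffusion loop.
* Off the cut locus, Ben Arous [BA1] expanded the kernel. Bailleul, Mesnager and Norris [BMN] proved that the bridge has Gaussian fluctuations of size $\sqrt t$.
* The cut locus is treated in [BBN, IT, NS], provided that no minimizer is abnormal.
* On certain step-two Carnot groups, integral formulas give asymptotics also on the abnormal set; see [LMZ].

In all these cases $p_te^{d^2/2t}$ lies between two powers of $t$. For $V=0$, a polynomial upper bound on this quantity always holds [St].

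Along a general abnormal minimizer, the best results I know are Léandre's formula, the lower bound with an $\epsilon$-loss in the exponent on groups [V], and the law of large numbers for the bridge [BN]. To my knowledge the next term was unknown even for the Martinet structure and the Engel group. Abnormal curves are known to affect the wave equation [Sa, CL1]. Stretched exponential decay on the diagonal was found by Ben Arous and Léandre [BL], where it is caused by a non-horizontal drift.

### Definitions

Let $\gamma:[0,L]\to M$ be a unit-speed minimizer from $a$ to $b$, and let $X_0,\dots,X_k$ be an orthonormal frame near it. The endpoint map $\mathcal E$ sends a control $u\in L^2$ to the endpoint of $\dot q=\sum u_iX_i(q)$, $q_0=a$.

The *corank* of $\gamma$ is the codimension of the image of $d\mathcal E$ at its control. An *abnormal lift* $\lambda(s)$ is a nonzero covector $\lambda(L)$ annihilating this image, transported along $\gamma$ by the flow of the control. It annihilates $D$, and it is *Goh* if it also annihilates $[D,D]$ at all times. Its *Hessian* is $\lambda(L)\,d^2\mathcal E$ on $\ker d\mathcal E$.

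When $\gamma$ is smooth we take $X_0=\dot\gamma$ on $\gamma$. We use *adapted coordinates* $(y,x,r)\in\mathbb R\times\mathbb R^k\times\mathbb R^{n-1-k}$, meaning that $\gamma(s)=(s,0,0)$ and $X_i=\partial_{x_i}$ on $\gamma$ for $i\ge1$. We write $w=(x,r)$. Our hypotheses are:

* **(H1)** $\gamma$ is the only minimizer from $a$ to $b$.
* **(H2)** *Regularity.* On a slightly larger interval, $\gamma$ is a smooth horizontal curve with a Goh lift for which the symmetric matrix $A_{ij}(s)=\frac12\langle\lambda(s),[X_i,[X_j,X_0]]\rangle$, $1\le i,j\le k$, is positive definite.
* **(H3)** *No conjugate point.* The Hessian at $v\in\ker d\mathcal E$ is at least $c\|x^v\|_{L^2}^2$ for some $c>0$, where $x^v$ is the $x$-component of the first variation of the path.
* **(H4)** $\gamma$ has corank one.

Conditions (H2) and (H3) are the standard second-order sufficient conditions [ASar]. The curve may be normal or strictly abnormal.

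In rank two, (H2) says that $\gamma$ is a regular abnormal extremal in the sense of Liu and Sussmann. Short arcs then satisfy (H1) by [LS], and (H3) by the proof of Lemma 2 below. This is the generic situation. By [CJT], generic structures of rank at least three have no nontrivial abnormal minimizers. For generic rank-two distributions, every nontrivial abnormal arc has corank one and is regular on an open set of times of full measure.

Put $c_{lij}(s)=\langle\lambda(s),[X_l,[X_i,X_j]]\rangle$. For $\xi\in\mathbb R^k$ and $v=(v_0,v')\in\mathbb R^{1+k}$, let
$$\phi_s(\xi,v)=(1+v_0)\,\xi^TA(s)\xi+\tfrac13\sum_{l,i,j\ge1}c_{lij}(s)\,\xi_l\xi_iv_j .$$
For $\zeta\in H^1(\mathbb R;\mathbb R^k)$ and $\nu\in L^2(\mathbb R)$, let
$$\Phi_s(\zeta,\nu)=-\int_{\mathbb R}\phi_s\big(\zeta,(\nu,\dot\zeta)\big),\qquad \mathsf e(\zeta,\nu)=\tfrac12\int_{\mathbb R}\big(\nu^2+|\dot\zeta|^2\big).$$
Finally, set
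$$K=\sup_{s\in[0,L]}\ \sup_{\mathsf e=1}\Phi_s,\qquad \Lambda=\int_0^L\operatorname{tr}A(s)^{1/2}ds,\qquad \kappa=\min_{e>0}\Big(e+\frac{\Lambda^2}{8Ke^3}\Big).$$
We shall see that $0<K<\infty$. The minimum is attained only at $e_*=(3\Lambda^2/8K)^{1/4}$, and $\kappa=\frac43e_*$.

### New results

**Theorem A.** *Under (H1)–(H4),*
$$\log p_t(a,b)=-\frac{L^2}{2t}-(\kappa+o(1))\sqrt{\frac Lt}.$$
*The inequality "$\le$" holds without (H4). In rank two,*
$$\kappa=\frac4{\sqrt3}\Big(\int_0^L\sqrt{A(s)/\max A}\;ds\Big)^{1/2}.$$

Put $h=\sqrt{t/L}$, and let $(y_s,x_s,r_s)$, $0\le s\le L$, be the position of the bridge at time $h^2s$.

**Theorem B.** *Assume (H1)–(H4).*

1. *Let $\mathsf s$ be uniform on $[0,L]$ and independent of the bridge. Then $\big(\mathsf s,(h^{-3/2}x_{\mathsf s+h\sigma})_{\sigma}\big)$ converges in law, locally uniformly in $\sigma\in\mathbb R$, to $(\mathsf s,Y)$. Given $\mathsf s$, the process $Y$ is the stationary solution of*
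$$dY=-(\kappa/\Lambda)A(\mathsf s)^{1/2}Y\,d\sigma+dW.$$
2. *Suppose the rank is two. Let $s_h$ be the first time at which $|x_s|$ is maximal, and let $\ell=3\kappa/16$. Then, in probability, $A(s_h)\to\max A$,*
$$\sup_{0\le s\le L}\Big|\frac{x_s}h-\operatorname{sgn}(x_{s_h})\,2\ell\operatorname{sech}\frac{s-s_h}{\ell h}\Big|\to0,$$
*and $(y_{s_h+h\sigma}-y_{s_h})/h\to\sigma-2\ell\tanh(\sigma/\ell)$ locally uniformly.*

The limit curve in part 2 is Euler's elastica with one loop. In particular, the $\sqrt t$-rescaled fluctuations are not tight in the uniform topology, in contrast with [BMN] and [H].

The next theorem makes no regularity assumption on minimizers.

**Theorem C.**

1. *Suppose the step is at most $m\ge2$ on a compact set $\mathcal K$. For every $\epsilon>0$ and all small $t$, uniformly in $a,b\in\mathcal K$,*
$$\log p_t(a,b)\ge-\frac{d(a,b)^2}{2t}-t^{-\frac{m-1}{m+1}-\epsilon}.$$
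2. *Suppose some minimizer from $a$ to $b$ has no Goh lift, or has corank one and an indefinite Hessian. Then $p_t(a,b)\ge t^Ne^{-d(a,b)^2/2t}$ for some $N$ and all small $t$.*

### Consequences

**Model spaces.** Take $X_0=\partial_y+x\partial_{r_1}+r_1\partial_{r_2}+x^2\partial_z$ and $X_1=\partial_x$. This is the Cartan group. Deleting $r_2$ gives the Engel group, and deleting $r_1$ as well gives the flat Martinet structure. Every segment of the $y$-axis satisfies (H1)–(H4), with $\lambda=dz$, $A=1$ and Hessian $2\|x^v\|_{L^2}^2$. In all three spaces, therefore,
$$\log p_t=-\frac{d^2}{2t}-\Big(\frac4{\sqrt3}+o(1)\Big)\frac d{\sqrt t}.$$
Thus the sharp Gaussian lower bound with a polynomial prefactor is false on Carnot groups in general. The exponent in Theorem C(1) is optimal for $m=3$.

**Rank two.** That lower bound fails on *every* rank-two manifold of dimension at least four. Indeed, regular abnormal extremals pass through each point of the dense open set where brackets of length three add a new direction [LS].

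**Step two.** There are no Goh lifts. So for $V=0$, Theorem C(2) and [St] give $\log p_t=-d^2/2t+O(\log(1/t))$ for every pair of points.

I do not determine the $o(1)$ term in Theorem A, the asymptotics in higher corank, or the optimal exponent for $m\ge4$.

The mechanism is visible in the Martinet case, where the bridge must satisfy $\int x^2\,dy=0$. Noise makes this integral positive. The path can suppress the noise, or it can cancel the noise's contribution by running backwards in a small loop. The two terms defining $\kappa$ are the costs of these two actions.

## 2. Preliminaries

We use the following known results.

**(T1)** [BN, Theorems 1.2 and 1.3] We have $t\log p_t\to-d^2/2$. Under (H1), the bridge converges uniformly in probability to $\gamma$.

**(T2)** On compact sets and for small $t$,
$$ce^{-Cd^2/t}\le p_t\le Ct^{-N}e^{-cd^2/t}.$$
See [JS, KS], and [BN, Theorem 1.1] for localization. In step at most $m$, local coordinates satisfy $c|q-q'|\le d(q,q')\le C|q-q'|^{1/m}$ [NSW].

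**(T3)** [F] Let $\mathbb Q$ have finite relative entropy with respect to Wiener measure. Under $\mathbb Q$, the coordinate process is a Brownian motion plus an adapted drift $\int f\,ds$, and the entropy equals $\frac12E_{\mathbb Q}\int|f|^2ds$.

**(T4)** [Sz, CL2] For real $\zeta\in H^1(\mathbb R)$,
$$\|\zeta\|_4^4\le3^{-1/2}\|\zeta\|_2^3\|\dot\zeta\|_2.$$
Equality holds exactly for multiples of translates and dilates of $\operatorname{sech}$. An optimizing sequence whose norms $\|\zeta\|_2,\|\dot\zeta\|_2$ have positive finite limits is precompact in $H^1$ modulo translations.

We write $O_P$ and $o_P$ for bounds in probability. For continuous local martingales $\mathcal M$ starting at $0$ and deterministic $\epsilon_h>0$, the exponential martingale inequality gives
$$\sup|\mathcal M|\le\langle\mathcal M\rangle/\epsilon_h+O_P(\epsilon_h).\tag{1}$$

**Lemma 1.** *We have $0<K<\infty$ and $\Phi_s\le K\mathsf e^3$. In rank two, the best constant at $s$ is $A(s)/24$. In that case, maximizing sequences with $\mathsf e\to4\ell$ converge in $H^1\times L^2$, modulo translation and the sign of $\zeta$, to*
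$$\zeta=2\ell\operatorname{sech}(\sigma/\ell),\qquad \nu=-2\operatorname{sech}^2(\sigma/\ell).$$

*Proof.* The dilation $(\zeta,\nu)\mapsto(\mu\zeta(\cdot/\mu),\nu(\cdot/\mu))$ multiplies $\mathsf e$ by $\mu$ and $\Phi_s$ by $\mu^3$. When $\mathsf e=1$, (T4) gives $\Phi_s\le C\|\zeta\|_2^{3/2}-c\|\zeta\|_2^2$, so $K<\infty$. A compactly supported $\zeta$ of small amplitude, with $\nu=-2$ on its support, gives $\Phi_s>0$.

In rank two, Cauchy–Schwarz and (T4) give
$$\frac{\Phi_s}{A(s)}\le3^{-1/4}\|\nu\|_2\|\dot\zeta\|_2^{1/2}\|\zeta\|_2^{3/2}-\|\zeta\|_2^2\le\frac9{256}\|\nu\|_2^4\|\dot\zeta\|_2^2\le\frac{\mathsf e^3}{24}.$$
The stated pair gives equality throughout. For a maximizing sequence, the last two inequalities force
$$\big(\|\nu\|_2^2,\|\dot\zeta\|_2^2,\|\zeta\|_2^2\big)\to(16\ell/3,\,8\ell/3,\,8\ell^3).$$
Then (T4) gives convergence of $\zeta$, and near-equality in Cauchy–Schwarz gives convergence of $\nu$. ∎

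Write $X_0w=H(y)w+O(|w|^2)$. The first variation of the path satisfies
$$\dot w=H(s)w+(v',0).\tag{2}$$
We write its $r$-component as $\dot r=Fx+Gr$.

**Lemma 2.** *Assume (H2) and (H3). There are adapted coordinates, positive definite matrices $R(y)$, and a smooth function $Z$ near $\gamma$ with the following properties. On $\gamma$, we have $Z=0$ and $dZ=\lambda$. Also $X_iZ=O(|w|^2)$ for $0\le i\le k$, and*
$$X_0Z+\sum_{i=0}^kv_iX_iZ=\phi_y(x,v)+r^TR(y)r+O\big(|w|^3+|v||w|(|r|+|w|^2)\big).\tag{3}$$
*In particular, $X_0Z\ge c|w|^2$ near $\gamma$, and $X_i^2Z$ and $\mathcal LZ$ are $O(|w|)$.*

*Proof.* Start with $Z_0=\lambda(y)\cdot r$. For $i\ge1$,
$$X_iZ_0=\sum_jb_{ij}(y)x_j+b_i(y)\cdot r+O(|w|^2),$$
and $(b_{ij})$ is symmetric by the Goh condition. Hence
$$Z_1=Z_0-\tfrac12\sum b_{ij}x_ix_j-\sum x_i\,b_i\cdot r$$
satisfies $X_iZ_1=O(|w|^2)$ for $i\ge1$.

On $\gamma$ we have $X_0Z_1=0$ and, for every field $Y$,
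$$YX_0Z_1=\tfrac d{ds}\langle\lambda,Y\rangle-\langle\lambda,[X_0,Y]\rangle=0.$$
So $X_0Z_1=Q_y(w)+O(|w|^3)$ for a quadratic form $Q_y$. In the expansion of $[X_i,[X_j,X_0]]Z_1$ on $\gamma$, only $X_iX_jX_0Z_1$ survives. Thus $Q_y(x,0)=x^TA(y)x$.

Integrating $dZ_1$ along a perturbed path shows that the Hessian is $2\int_0^LQ_s(w)\,ds$, with $w$ solving (2). On short arcs $\|r\|_2\le CL\|x\|_2$, which proves the earlier claim that they satisfy (H3).

Every $x\in H_0^1$ with $r_0=r_L=0$ arises from some $v\in\ker d\mathcal E$, since $v_0$ can be chosen to cancel the variation of $y_L$. By (H3) and density, $\int Q_s(w)$ is coercive on $\{x\in L^2:r_0=r_L=0\}$. This is the kernel of a finite-rank map on the space of pairs $(r_0,x)$. Hence, for large $N$ and small $\delta>0$, we have $A>\delta$ and
$$\int_0^L\big(Q_s(w)-\delta|w|^2\big)ds+N|r_0|^2+N|r_L|^2\ge0\tag{4}$$
for all solutions of $\dot r=Fx+Gr$.

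Solve backwards the Riccati equation
$$r^T\dot Pr+\min_x\big[Q_s(w)-\delta|w|^2+2r^TP(Fx+Gr)\big]=0,\qquad P(L)=N\,\mathrm{Id}.$$
While the solution exists, $r^TP(s)r$ is the minimum of $\int_s^L(Q-\delta|w|^2)+N|r_L|^2$ over paths with $r_s=r$. Taking $x=0$ bounds this above by $C|r|^2$. Extending a path to $[0,s]$ with $x=0$ and using (4) bounds it below by $-C|r|^2$. So $P$ exists on a neighbourhood of $[0,L]$.

For $Z=Z_1+r^TP(y)r$ we still have $X_iZ=O(|w|^2)$, and the quadratic part of $X_0Z$ is at least $\delta|w|^2$. Completing the square writes it as $(x-\Pi r)^TA(x-\Pi r)+r^TRr$. Replace $x$ by $x-\Pi(y)r$; the coordinates remain adapted.

For $j\ge1$, let $C^j_y(x)$ be the quadratic part of $X_jZ$ at $r=0$. On $\gamma$,
$$\partial_l(\partial_iC^j-\partial_jC^i)=X_l[X_i,X_j]Z=c_{lij}.$$
Subtract the cubic $\frac13\sum_ix_iC^i_y(x)$ from $Z$. By Euler's identity, this replaces $C^j$ by
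$$\tfrac13\sum_ix_i(\partial_iC^j-\partial_jC^i)=\tfrac13\sum_{l,i}c_{lij}x_lx_i.$$
This proves (3). ∎

## 3. The upper bound in Theorem A

Assume (H1)–(H3), and use the coordinates of Lemma 2. Let $q_s$ be the diffusion at time $h^2s$, where $t=Lh^2$.

### Step 1. The bridge as a controlled process

Let $L'=L-h^{20}$. If $\rho_h\to0$ slowly enough, then with bridge probability tending to one,
$$|y_s-s|+|w_s|\le\rho_h\ \text{ on }[0,L],\qquad d(q_s,b)\le h^4\ \text{ on }[L',L].$$
The first statement is (T1). For the second, the strong Markov property bounds the additional failure probability by the supremum of $p_\tau(q,b)/p_t(a,b)$ over $\tau\le h^{22}$ and $q$ near $\gamma$ with $d(q,b)\ge h^4$. This tends to zero by (T2).

Let $\mathcal A$ be the event that these conditions hold up to time $L'$. Realize $q$, stopped on leaving the chart, on Wiener space. Let $\mathbb Q$ have density proportional to $1_{\mathcal A}\,p_{h^{22}}(q_{L'},b)$. Under $\mathbb Q$, the path on $[0,L']$ is the bridge conditioned on $\mathcal A$. By (T2), the relative entropy satisfies
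$$\operatorname{Ent}\le-\log p_t(a,b)+O(\log(1/h)).$$

We now work under $\mathbb Q$. By (T3), there are a Brownian motion $W=(W^0,W')$ and an adapted $v=(v_0,v')$ such that, for smooth $f$,
$$df(q)=\Big(X_0f+\sum v_iX_if+h^2\mathcal Lf\Big)ds+h\sum X_if\,dW^i,\tag{5}$$
and
$$h^2\operatorname{Ent}=\frac{L'}2+E\int_0^{L'}v_0\,ds+\frac12EI,\qquad I=\int_0^{L'}|v|^2ds.$$

### Step 2. A priori bounds

This step is a stochastic version of the optimality argument of [LS]. Put $J=\|w\|_{L^2[0,L']}$ and $S=\sup|w|$. Apply (5) to $Z$ and to $|w|^2$. Using $Z(q_{L'})=O(h^4)$ and $\int|w|^2|v|\le SJ\sqrt I$, we obtain
$$J^2\le C\big(S^2I+h\sup|\mathcal M|+h^4\big),\qquad\langle\mathcal M\rangle\le CS^2J^2,\tag{6}$$
$$S^2\le C\big(J^2+J\sqrt I+h^2+h\sup|\mathcal M'|\big),\qquad\langle\mathcal M'\rangle\le CJ^2,\tag{7}$$
for martingales $\mathcal M,\mathcal M'$.

Let $\Sigma=EJ+EI+h$. Since $J,S\le C\rho_h$, we have $EJ^2=o(\Sigma)$, and hence $E[J\sqrt I]=o(\Sigma)$. The Burkholder–Davis–Gundy inequality and (7) give $ES^2=o(\Sigma)$. The same inequality gives $hE\sup|\mathcal M|=o(\Sigma^2)$. Taking square roots and then expectations in (6) yields $EJ=o(\Sigma)$.

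Thus $\Sigma\sim EI+h$. Applying (5) to $y$ gives
$$E\int v_0\,ds=O\big(h^2+EJ+E[J\sqrt I]\big)=o(EI+h).$$
Therefore
$$h\Big(-\log p_t(a,b)-\frac{L^2}{2t}\Big)\ge(1+o(1))\frac{EI}{2h}-o(1).\tag{8}$$
It suffices to prove $\liminf EI/2h\ge\kappa$ along any sequence for which $EI=O(h)$.

Along such a sequence, $I=O_P(h)$, $J=o_P(h)$ and $S^2=o_P(h)$. By (1), with $\epsilon_h=h^2$ and $\epsilon_h=h$ respectively,
$$h\sup|\mathcal M|\le o_P(1)J^2+O_P(h^3),\qquad h\sup|\mathcal M'|=O_P(h^2).$$
Inserting these bounds in (6) and (7) gives $J^2\le O_P(h^{3/2})J+O_P(h^3)$. Hence
$$J=O_P(h^{3/2}),\qquad S=O_P(h),\qquad h\sup|\mathcal M|=O_P(h^{7/2}).$$
Since $X_ir=O(|w|)$, (5) also gives, uniformly in $s,s'$,
$$|r_s-r_{s'}|\le CJ|s-s'|^{1/2}+O_P(h^2).\tag{9}$$
In particular $\sup|r|=O_P(h^{3/2})$. Now (3), (5) and $|y_s-s|\le\rho_h$ imply
$$\int_0^{L'}\big(\phi_s(x_s,v_s)+r_s^TR(s)r_s\big)ds=o_P(h^3).\tag{10}$$

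### Step 3. Separating small fluctuations from loops

Use the time $\sigma=s/h\in[0,T_h]$, where $T_h=L'/h$, and put $\xi=x/h$. For the rest of this section, $\|\cdot\|$ is the $L^2(d\sigma)$ norm. The quantities $\|v\|$, $\|\xi\|$ and $\|\xi\|_\infty$ are $O_P(1)$. With $\hat W_\sigma=h^{-1/2}W_{h\sigma}$, equation (5) gives
$$d\xi=\tilde v\,d\sigma+\sqrt h\,\big(d\hat W'+O(\rho_h)\,d\hat W\big),\qquad\|\tilde v-v'\|=O_P(h).\tag{11}$$

Let $\eta=h^{1/4}$. Choose a smooth concave nondecreasing $\vartheta$ with $\vartheta(\tau)=\tau$ on $[0,1]$ and $\vartheta$ constant on $[2,\infty)$. Put $\chi(\xi)=\eta\,\vartheta(|\xi|/\eta)\,\xi/|\xi|$. Then $D\chi$ is symmetric, and
$$0\le D\chi\le\min(1,2\eta/|\xi|),\qquad|\chi|\le2\eta,\qquad|D^2\chi|\le C/\eta.$$
Define
$$\beta=\chi(\xi),\qquad\zeta^0=\xi-\beta,\qquad f=D\chi(\xi)\tilde v,\qquad g=\tilde v-f.$$
Pointwise,
$$|f|^2+|g|^2\le|\tilde v|^2,\qquad\beta^TA\beta+(\zeta^0)^TA\zeta^0\le\xi^TA\xi,\qquad|\xi||f|\le2\eta|\tilde v|.\tag{12}$$

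The set $\mathcal B=\{\sigma:|\xi_\sigma|>\eta\}$ has measure $O_P(h^{-1/2})$. By Itô's formula, $d\zeta^0=g\,d\sigma+d\mathcal N$. Here the martingale part of $\mathcal N$ has bracket $O(h|\mathcal B|)=O_P(h^{1/2})$, and its drift has total variation $O(h|\mathcal B|/\eta)=O_P(h^{1/4})$.

Let $d\varepsilon=-\varepsilon\,d\sigma+d\mathcal N$, with $\varepsilon_0=0$. Apply Itô's formula to $|\varepsilon|^2$. Its martingale term has bracket at most $Ch\|\varepsilon\|^2$, so (1) gives
$$\|\varepsilon\|_\infty^2+\|\varepsilon\|^2\le O_P(h^{1/4})\|\varepsilon\|_\infty+C\sqrt h\,\|\varepsilon\|^2+O_P(\sqrt h).$$
Both norms of $\varepsilon$ are therefore $o_P(1)$.

The path $\zeta=\zeta^0-\varepsilon$ is absolutely continuous, with $\dot\zeta=g+\varepsilon$. Note that $\zeta^0$ vanishes at $0$ and $T_h$. Extend $\zeta$ by zero to the left and by $\zeta_{T_h}e^{-(\sigma-T_h)}$ to the right. Extend $\nu=v_0$ by zero, and put $e=\mathsf e(\zeta,\nu)$. By (12),
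$$I/2h\ge e+\tfrac12\|f\|^2-o_P(1).\tag{13}$$

Let $B=\int\beta^TA(h\sigma)\beta\,d\sigma$. In the terms of $\int\phi_{h\sigma}(\xi,v)\,d\sigma$ that contain $v$, replace $(\xi,v')$ by $(\zeta^0,g)$. By (11) and (12), the error is $O(\eta\|\xi\|\|v\|)+o_P(1)=o_P(1)$. Replacing $(\zeta^0,g)$ by $(\zeta,\dot\zeta)$ also costs $o_P(1)$. Thus (10) and (12) give
$$B+ch^{-3}\int|r|^2ds\le-\int_{\mathbb R}\phi_{h\sigma}\big(\zeta,(\nu,\dot\zeta)\big)d\sigma+o_P(1),$$
where $\phi_s$ is extended constantly beyond $[0,L]$.

To freeze the coefficients, let $p=\lceil h^{-1/2}\rceil$. For some integer $0\le i<p$, the unit neighbourhood of $2i+2p\mathbb Z$ carries at most a fraction $1/p$ of $\|\zeta\|_{H^1}^2$. Multiply $\zeta$ by $\min(1,\operatorname{dist}(\sigma,2i+2p\mathbb Z))$. This changes it by $o_P(1)$ in $H^1$.

Cutting at these lattice points gives disjointly supported pairs $(\zeta_j,\nu_j)$, whose energies satisfy $\sum e_j=e+o_P(1)$. On each piece the coefficients are within $O(\sqrt h)$ of their values at some $s_j\in[0,L]$. Hence
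$$B+ch^{-3}\int|r|^2ds\le\sum_j\Phi_{s_j}(\zeta_j,\nu_j)+o_P(1)\le K\sum_je_j^3+o_P(1)\le Ke^3+o_P(1).\tag{14}$$

### Step 4. The cost of confinement

Apply Itô's formula to $\frac12\chi(\xi)^TA(h\sigma)^{1/2}\chi(\xi)$. The boundary terms are $O(\eta^2)$. The term from the time dependence and the bracket of the martingale term are both $O(h\|\beta\|^2)$. The Hessian in $\xi$ is bounded and equals $A^{1/2}$ off $\mathcal B$. Therefore
$$-\int\beta^TA^{1/2}f\,d\sigma=\frac\Lambda2+o_P(1).\tag{15}$$
By Cauchy–Schwarz, $B\|f\|^2\ge\Lambda^2/4-o_P(1)$.

The vector $(I/2h,\,e,\,\|f\|^2,\,B)$ is tight. By (13)–(15), every subsequential limit in law $(\bar I,\bar e,\bar F,\bar B)$ satisfies, almost surely,
$$\bar I\ge\bar e+\frac{\bar F}2\ge\bar e+\frac{\Lambda^2}{8\bar B}\ge\bar e+\frac{\Lambda^2}{8K\bar e^3}\ge\kappa.\tag{16}$$
Fatou's lemma and (8) prove the upper bound. ∎

## 4. The lower bound in Theorem A

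An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(h^N)$ for every $N$. Write $F\prec h^c$, or $F=O_\prec(h^c)$, if $|F|\le h^{c-\epsilon}$ w.o.p. for every $\epsilon>0$. Such bounds are understood uniformly in parameters. For continuous local martingales, $\langle\mathcal M\rangle\prec h^{2c}$ implies $\sup|\mathcal M|\prec h^c$.

Fix a time horizon $T$ and put $t=Th^2$. For an adapted control $u$, bounded uniformly in $h$, define
$$dq=\sum X_i(q)\circ(u_i\,ds+h\,dW^i),\quad q_0=a,\qquad\mathcal C(u)=\frac1{2h^2}\int_0^T|u|^2ds+\frac1h\int_0^Tu\cdot dW.$$
Outside a compact neighbourhood $\mathcal U$ of $\gamma$ we may modify the coefficients, so that in coordinates they are bounded with bounded derivatives.

**Lemma 3.** *Let $\varrho$ be a positive power of $h$. Suppose that, with probability at least $h^N$, the path stays in $\mathcal U$, $d(q_T,b)\le\varrho$, and $\mathcal C(u)\le d(a,b)^2/2t+\Delta$. Then, for $t'=(1+\varrho)t$,*
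$$\log p_{t'}(a,b)\ge-\frac{d(a,b)^2}{2t'}-\Delta-\frac{C\varrho}t-C\log\frac1t.$$

*Proof.* Write $\mathcal L=\frac12\sum X_i^2+\sum\alpha_iX_i$. By Girsanov's theorem, the weight $\exp(-\mathcal C(u-h^2\alpha(q)))$ turns $q$ into the $h^2\mathcal L$-diffusion until it leaves $\mathcal U$. This cost differs from $\mathcal C(u)$ by $O(1)$ w.o.p. Now use the Chapman–Kolmogorov equation and $p_{\varrho t}(q_T,b)\ge ce^{-C\varrho/t}$, from (T2). ∎

Every small time is of the form $t'$, and $t'\sim t$.

**Lemma 4.** *Let $u^\theta$ be uniformly bounded controls, uniformly Lipschitz in a parameter $\theta$ that ranges over a fixed product of balls in $\mathbb R^n$.*

1. *If $f(q_T^\theta)-F(\theta)\prec h^c$, where $f$ and $F$ have Lipschitz constants $\prec1$, then the same bound holds for the supremum over $\theta$.*
2. *Suppose that on an event $\mathcal G$ of probability at least $1/2$, some random $\theta$ satisfies $q_T^\theta=b$. Then some deterministic $\theta$ satisfies $P\big(\mathcal G,\ d(q^\theta_T,b)\le h^2\big)\ge h^N$, with $N$ independent of $h$.*

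*Proof.* Standard SDE estimates give $E|q_T^\theta-q_T^{\theta'}|^p\le C_p|\theta-\theta'|^p$ for all $p$. By Kolmogorov's criterion, $\theta\mapsto q_T^\theta$ is $\frac12$-Hölder with constant $\prec1$. Take a grid whose mesh is a sufficiently high power of $h$. It has polynomially many points. The union bound gives part 1. The pigeonhole principle and (T2) give part 2. ∎

### The controls

Take $T=L$. Choose $s_*\in(0,L)$ and smooth compactly supported $(\zeta,\nu)$ of energy $e_*$, with $B=\Phi_{s_*}(\zeta,\nu)>0$ as close to $Ke_*^3$ as desired. Put $\omega=\Lambda/2B$, and let
$$dU=-h^{-1}\omega A(s)^{1/2}U\,ds+h\,dW',\qquad U_0=0.$$
For every smooth matrix function $\Gamma$,
$$\sup|U|\prec h^{3/2},\qquad\sup_s\Big|\int_0^s\Gamma U\Big|\prec h^2,\qquad\int_0^LU^TAU\,ds=h^3B+O_\prec(h^{7/2}).\tag{17}$$
The first bound is the usual Gaussian estimate, since the variance is $O(h^3)$. The second follows from $U\,ds=h\omega^{-1}A^{-1/2}(h\,dW'-dU)$ and integration by parts. The third is Itô's formula for $\frac12U^TA^{1/2}U$.

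Choose a linear map $\pi$ to $\mathbb R^{n-k-2}$ such that $(y-L,x,\pi r,Z)$ is a chart centred at $b$. By (H4), the image of $d\mathcal E$ is $\ker\lambda(L)$. So there is a smooth matrix function $g$ such that, for every $\theta_r$, the solution $\bar w=(\bar x,\bar r)$ of (2) with $v'=g\theta_r$ and $\bar w_0=0$ has $\pi\bar r_L=\theta_r$.

For $\theta=(\theta_y,\theta_x,\theta_r,\theta_z)\in[-1,1]^n$, put
$$\mu=(1-h^{1/8}\theta_z)^{1/3},\qquad x^{\rm loop}_s=\mu h\,\zeta\Big(\frac{s-s_*}{\mu h}\Big),\qquad x^{\rm end}_s=h^{1/4}(s-L+h)_+\,\theta_x.$$
Use the control $u^\theta=(1+v_0,v')$, where
$$v_0=\nu\Big(\frac{s-s_*}{\mu h}\Big)+h^{3/4}\theta_y,\qquad v'=-h^{-1}\omega A^{1/2}U+\dot x^{\rm loop}+\dot x^{\rm end}+h^{7/4}g\theta_r.$$
To make it bounded, drop the first term of $v'$ whenever its norm exceeds one. By (17), w.o.p. this never happens. The loop occupies a time interval of length $O(h)$, so (17) gives
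$$\frac12\int|v|^2ds=h\Big(\mu e_*+\frac{\Lambda^2}{8B}\Big)+O_\prec(h^{5/4}).\tag{18}$$

### The endpoint

We may assume $X_i=\partial_i+O(|w|\wedge1)$ globally, with $\partial_0=\partial_y$. The transversal driving signal $\int v'+hW'$ is $\prec h$ in supremum norm and $\prec h^{3/2}$ in $L^2(ds)$. The difference between $w$ and this signal, placed in the $x$-component, has differential
$$O(|w|+h^2)\,ds+h\,O(|w|\wedge1)\,dW.$$
Gronwall's lemma first gives $\sup|w|\prec h$. The martingale term is then $\prec h^2$, and a second application gives $\|w\|_{L^2}\prec h^{3/2}$. It follows that
$$y_s=s+\int_0^sv_0+hW^0_s+O_\prec(h^{3/2}).\tag{19}$$
In particular, $\sup|y_s-s|\prec h^{3/4}$, and the path stays in $\mathcal U$ w.o.p.

Let $\tilde w=w-(U+x^{\rm loop}+x^{\rm end},0)-h^{7/4}\bar w$. Since $\int|w||v|\prec h^2$,
$$\tilde w_s=\int_0^sH\tilde w+\int_0^sH\,(U+x^{\rm loop}+x^{\rm end},0)+O_\prec(h^2).$$
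The second integral is $\prec h^2$ by (17), so $\sup|\tilde w|\prec h^2$. Consequently
$$\sup|r|\prec h^{7/4},\qquad\|x-U-x^{\rm loop}\|_{L^2}\prec h^{7/4}.$$
Itô's formula and (3) now give
$$Z(q_L)=\int_0^L\phi_s(U+x^{\rm loop},v)\,ds+O_\prec(h^{13/4}).$$
Off the loop interval, $|v|\prec h^{1/4}$, so that part of the integral is $h^3B+O_\prec(h^{13/4})$. On the loop interval, $U$ has $L^2$ norm $\prec h^2$, and $v$ differs from the loop control by $O_\prec(h^{1/2})$. That part is therefore $-\mu^3h^3B+O_\prec(h^{7/2})$. Altogether,
$$\begin{aligned}
y_L-L&=Lh^{3/4}\theta_y+O_\prec(h),& x_L&=h^{5/4}\theta_x+O_\prec(h^{3/2}),\\
\pi r_L&=h^{7/4}\theta_r+O_\prec(h^2),& Z(q_L)&=Bh^{25/8}\theta_z+O_\prec(h^{26/8}).
\end{aligned}$$

Divide each component by its leading coefficient. By Lemma 4(1), the resulting continuous map of $\theta$ is w.o.p. uniformly within $o(1)$ of the identity. By Brouwer's theorem it has a zero, at which $q_L^\theta=b$. Lemma 4(2) gives a deterministic $\theta$ such that $d(q_L^\theta,b)\le h^2$ with probability at least $h^N$.

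Finally, $h^{-1}\int v\cdot dW\prec h^{-1/2}$. So (18) and (19) give, w.o.p.,
$$\mathcal C(u^\theta)=\frac L{2h^2}+\frac{y_L-L}{h^2}+\frac1h\Big(e_*+\frac{\Lambda^2}{8B}+o(1)\Big).$$
The middle term is bounded when $d(q_L,b)\le h^2$. Apply Lemma 3 with $\varrho=h^2$, and then let $B\to Ke_*^3$. This proves the lower bound. The rank-two formula follows from $K=\max A/24$. ∎

## 5. Proof of Theorem B

Return to the notation of Section 3. It suffices to work under $\mathbb Q$, since conditioning on $\mathcal A$ changes the law of the bridge by $o(1)$ in total variation, and the interval $[L',L]$ was controlled in Step 1.

Theorem A and (8) give $\limsup EI/2h\le\kappa$. Hence every inequality in (16) is almost surely an equality. Thus, in probability,
$$e\to e_*,\qquad B\to Ke_*^3,\qquad\|f\|^2\to\tfrac23e_*,\tag{20}$$
and (14) is asymptotically an equality throughout.

In particular $\int|r|^2ds=o_P(h^3)$, so (9) gives $\sup|r|=o_P(h^{3/2})$. A change of adapted coordinates alters $x$ and $y$ by $O(|r|+|w|^2)=o_P(h^{3/2})$. We may therefore keep the coordinates of Lemma 2.

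**Part 1.** Let $\omega=\kappa/\Lambda$. By (15) and (20),
$$\|f+\omega A^{1/2}\beta\|^2=\|f\|^2-\omega\Lambda+\omega^2B+o_P(1)\to0.$$
Fix $R$, and let $\mathcal W=[\mathsf s/h-R,\mathsf s/h+R]$. Averaging over $\mathsf s$ gives
$$\int_{\mathcal W}\big(|\xi|^2+|\tilde v|^2\big)=O_P(h),\qquad\int_{\mathcal W}|f+\omega A^{1/2}\beta|^2=o_P(h).$$
By (11), the process $Y^h_\sigma=h^{-1/2}\xi_{\mathsf s/h+\sigma}$ is $O_P(1)$ uniformly on $[-R,R]$. Since $\sqrt h\ll\eta$, we have $\beta=\xi$ and $f=\tilde v$ on $\mathcal W$ with probability tending to one.

Therefore $Y^h$ satisfies the integral form of the stated Ornstein–Uhlenbeck equation on $[-R,R]$, up to a uniformly $o_P(1)$ error. The driving Brownian motion is independent of $\mathsf s$. The average of $|Y^h_{-R}|^2$ over $\mathsf s$ is at most $\|\xi\|^2/L$, so the initial values are tight uniformly in $R$. Use variation of constants, let $h\to0$, and then let $R\to\infty$.

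**Part 2.** Asymptotic equality in (14) gives $\sum e_j\to e_*$ and $\sum e_j^3\to e_*^3$. So one piece carries energy $e_*+o_P(1)$, and the others together carry energy $o_P(1)$. Those others tend to zero uniformly, by the inequality $\|\zeta\|_\infty^2\le\|\zeta\|\|\dot\zeta\|$.

For the large piece, $A(s_j)\to\max A$ and $(\zeta_j,\nu_j)$ is asymptotically maximizing. By Lemma 1 it converges, modulo translation and sign, to the soliton with $\ell=e_*/4=3\kappa/16$. Since $\|\xi-\zeta\|_\infty=o_P(1)$, this proves the statements about $x$ and $A(s_h)$. Because $\zeta=o_P(1)$ outside $[0,T_h]$, both $s_h/h$ and $(L-s_h)/h$ tend to infinity.

Finally, (5) and Lévy's modulus of continuity give
$$y_{s'}-y_s=\int_s^{s'}(1+v_0)+o_P(h),$$
uniformly for $|s-s'|\le Rh$. Integrating $1-2\operatorname{sech}^2(\sigma/\ell)$ gives the statement about $y$. ∎

## 6. Proof of Theorem C

Take $T=1$ and $h=\sqrt t$. Let $\bar u$ be the control of a constant-speed minimizer, so that $|\bar u|=d(a,b)$. An orthonormal frame exists near the minimizer because it is a simple arc.

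Let $P_s$ be the flow of $\sum\bar u_iX_i$. Let $Y_i(s,\cdot)$ be the pull-back of $X_i$ by $P_s$, written in a chart centred at $a$ and cut off away from $0$. All spatial derivatives of $Y_i$ are bounded and Lipschitz in $s$. For the controlled process of Section 4, $z_s=P_s^{-1}(q_s)$ solves
$$dz=\sum Y_i(s,z)\circ\big((u_i-\bar u_i)\,ds+h\,dW^i\big),\qquad z_0=0,$$
and $q_1=b$ is equivalent to $z_1=0$. The set of minimizers with endpoints in $\mathcal K$ is compact, so finitely many frames and charts suffice and the bounds in part 1 are uniform.

### Part 1

Put $\tau=t^{(m-1)/(m+1)}$ and $\delta=h\sqrt\tau$, so that $h^2\le\delta$. Let
$$dU=-\tau^{-1}U\,ds+h\,dW,\qquad U_0=0,$$
in $\mathbb R^{k+1}$, and use $u=\bar u-U/\tau$. Since $\sup|U|\prec\delta$, truncating $U/\tau$ at norm one has no effect w.o.p.

With $G_{ij}=DY_i\,Y_j$, integration by parts gives
$$z_s=\sum_iY_i(s,z_s)U^i_s-\sum_i\int_0^s\partial_sY_i\,U^i-\sum_{i,j}\int_0^sU^iG_{ij}\circ dU^j.$$
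Written in Itô form, the last sum is $\prec\delta^2/\tau+h\delta+h^2\le3h^2$. Thus $\sup|z|\prec\delta$, and replacing $z$ by $0$ in all coefficients costs $O_\prec(\delta^2)$. Also, $\int G_{ij}(s,0)\,d(U^iU^j)\prec\delta^2$, by another integration by parts. Hence
$$z_1=\sum_j\Xi_j+O_\prec(\delta^2),\qquad\Xi_j=\int_0^1\Big(Y_j(s,0)+\sum_{i<j}(G_{ji}-G_{ij})(s,0)\,U^i\Big)dU^j.$$

The components of $U$ are independent. Conditionally on $(U^i)_{i<j}$, the vector $(\Xi_j,\int\bar u_j\,dU^j)$ is centred Gaussian. Its variance is bounded whenever these earlier components are bounded by one, which holds w.o.p. It then has norm at most $\delta^2$ with conditional probability at least $c\delta^{2(n+1)}$. Conditioning successively on $j=0,\dots,k$, we find that all these vectors have norm at most $\delta^2$ with probability at least $h^N$.

Moreover,
$$\mathcal C(u)=\frac{d(a,b)^2}{2t}+\frac1t\int\bar u\cdot dU+O_\prec(1/\tau).$$
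By (T2), Lemma 3 applies with $\Delta=h^{-\epsilon}/\tau$ and $\varrho=h^{-\epsilon}\delta^{2/m}$, for small $\epsilon>0$. Since $\delta^{2/m}/t=1/\tau$, part 1 follows.

### Part 2

For $u=\bar u+h\dot\varphi$ with $\dot\varphi$ bounded, the stochastic Taylor formula gives
$$z_1=h\,l(W+\varphi)+h^2\,\mathsf Q(W+\varphi)+O_\prec(h^3),\tag{21}$$
where
$$l(\psi)=\sum_i\int Y_i(s,0)\,d\psi^i_s,\qquad\mathsf Q(\psi)=\sum_{i,j}\iint_{s'<s}DY_i(s,0)Y_j(s',0)\circ d\psi^j_{s'}\circ d\psi^i_s.$$
Let $\mathsf B$ be the symmetric bilinear form of $\mathsf Q$. On Cameron–Martin paths, $l$ represents $d\mathcal E$. Let $\pi_1$ and $\pi_2$ be the orthogonal projections onto its image and the complement. Then $2\pi_2\mathsf Q|_{\ker l}$ represents the vector-valued Hessian.

A *regular zero* is a path $\varphi_0\in\ker l$ such that $\pi_2\mathsf Q(\varphi_0)=0$ and $\pi_2\mathsf B(\varphi_0,\cdot)$ maps $\ker l$ onto $(\operatorname{im}l)^\perp$. Under either hypothesis, a regular zero exists and the minimizer is normal, that is, $\bar u_i=\langle\lambda_0,Y_i(s,0)\rangle$ for some $\lambda_0$.

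* Suppose there is no Goh lift. Then the claim follows from three standard facts [AS, Chapter 20; ABB, Chapter 12]. The Hessian of a non-Goh lift has infinite negative index. If this holds for every lift, there is a regular zero. A minimizer that is not normal has a Goh lift.
* Suppose the corank is one and the Hessian is indefinite. The regular zeros of an indefinite scalar form span $\ker l$. By the implicit function theorem, each is tangent to a curve in $\mathcal E^{-1}(b)$. Minimality then makes $\bar u$ orthogonal to $\ker d\mathcal E$, which is normality.

By density and the implicit function theorem, we may take $\dot\varphi_0$ bounded. Choose linear right inverses $g_1$ of $l$ and $g_2$ of $2\pi_2\mathsf B(\varphi_0,\cdot)|_{\ker l}$, with values in paths of bounded derivative. Put
$$\varphi_\theta=g_1\theta_1+g_2\theta_2+R\varphi_0,\qquad|\theta_1|\le R_1,\quad|\theta_2|\le R_2.$$
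By (21) and Lemma 4(1), the following hold w.o.p., uniformly in $\theta$:
$$h^{-1}\pi_1z_1=\theta_1+l(W)+o(1),$$
$$R^{-1}h^{-2}\pi_2z_1=\theta_2+2\pi_2\mathsf B(W+g_1\theta_1,\varphi_0)+R^{-1}\pi_2\mathsf Q(W+g_1\theta_1+g_2\theta_2)+o(1).$$

The expressions $l(W+\varphi_\theta)$, $\mathsf Q(W+\varphi_\theta)$ and $\int\dot\varphi_\theta\cdot dW$ are polynomials in $(\theta,R)$. Their finitely many random coefficients do not depend on $h$. Fix an event $\mathcal G$ of probability at least $3/4$ on which these coefficients are bounded.

Choose $R_1$, then $R_2$, then $R$ large. On $\mathcal G$, apart from a negligible event, the two right-hand sides above are then within $R_1/2$ of $\theta_1$ and $R_2/2$ of $\theta_2$. Brouwer's theorem gives a $\theta$ with $z_1=0$. By Lemma 4(2), some deterministic $\theta$ satisfies $P(\mathcal G,\ d(q_1,b)\le h^2)\ge h^N$.

On this event, apart from a negligible one, (21) gives $l(W+\varphi_\theta)=O(h)$. By normality,
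$$\mathcal C(u)=\frac{d(a,b)^2}{2t}+\frac1h\langle\lambda_0,l(W+\varphi_\theta)\rangle+\frac12\int|\dot\varphi_\theta|^2+\int\dot\varphi_\theta\cdot dW=\frac{d(a,b)^2}{2t}+O(1).$$
Lemma 3, with $\varrho=h^2$, completes the proof. ∎
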